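\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\al}{\alpha}
\newcommand{\s}{\sigma}
\newcommand{\wt}{\widetilde}
\newcommand{\ft}{\widehat}
\newcommand{\cj}{\overline}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\case}[1]{\medskip\noindent$\bullet$ {\bf #1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

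\begin{document}

\title[Almost sure global well-posedness of NLS on $\T^4$]
{Almost sure global well-posedness of the energy-critical nonlinear Schr\"odinger equation on $\T^4$ above $H^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q55, 35R60, 60G15}
\keywords{Schr\"odinger equation; random initial data; global well-posedness; metric entropy}

\begin{abstract}
We study the defocusing cubic nonlinear Schr\"odinger equation on $\T^d$, $d\geq4$, with Gaussian data of infinite energy. In the energy-critical case $d=4$, we prove almost sure global well-posedness for the canonical Gaussian measures on $H^s(\T^4)$ for every $s>\frac12$. This reaches half a derivative below scaling, and the nonlinear part of the solution stays in $H^1$. In the energy-supercritical case $d\geq5$, we construct global weak solutions for $s>1-\frac2d$. No invariant measure is used. The energy bound comes from a covering estimate for the set of all solutions with bounded energy, combined with Gaussian isoperimetry.
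\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u=|u|^2u,\\
u|_{t=0}=u_0,
\end{cases}
\qquad x\in\T^d=(\R/2\pi\Z)^d,\quad d\geq4,
\end{equation}
with the random data
\begin{equation}\label{IV}
u_0=u_0^\omega=\sum_{n\in\Z^d}\frac{g_n(\omega)}{\sqrt{1+|n|^{2\al}}}\,e^{in\cdot x}.
\end{equation}
The $g_n$ are independent standard complex Gaussians. Almost surely, $u_0\in H^s$ exactly when $s<\al-\frac d2$. Thus the energy
\[
H(u)=\frac12\int|\nabla u|^2+\frac14\int|u|^4
\]
of $u_0$ is infinite when $\al\leq\frac d2+1$. We prove that solutions are nevertheless global when $\al>\frac d2+1-\frac2d$.

\subsection{Deterministic Theory}

The scaling-critical regularity for \eqref{NLS} is $\frac d2-1$.
\begin{itemize}
\item For $d=4$ the equation is energy-critical. Yue \cite{Yue1} proved global well-posedness in $H^1(\T^4)$, building on \cite{HTT,IP,BD,KV}. See \cite{Kwak} for the energy-critical power in other dimensions.
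\item Below the critical regularity, one does not expect well-posedness for general data \cite{CCT}.
\item For $d\geq5$ the equation is energy-supercritical. Finite energy data have global weak solutions, but in some dimensions smooth solutions on $\R^d$ blow up \cite{MRRS}.
\end{itemize}

\subsection{Random Initial Data}

The local theory for \eqref{IV} extends far below scaling. After Bourgain's work on $\T^2$ \cite{B96}, almost sure local well-posedness below $H^1$ was proved by Nahmod-Staffilani \cite{NS} for the quintic NLS on $\T^3$ and by Yue \cite{Yue2} for \eqref{NLS}. Deng-Nahmod-Yue \cite{DNY3} reached every $s>-\frac12$ for the renormalized cubic equation, and Luo \cite{Luo} treated non-algebraic powers.

Global solutions are usually obtained from an invariant measure \cite{B94,B96}, which ties the result to special laws of the data. Colliander-Oh \cite{CO} showed that this can be avoided. For the Wick ordered cubic NLS on $\T$, they combined Bourgain's high-low method \cite{B98} with the invariance of the law of \eqref{IV} under the \emph{linear} flow, and obtained global solutions for $s>-\frac1{12}$. That range is subcritical for scaling.

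Supercritical global results followed in two settings. For wave equations, the Duhamel integral gains a derivative, and an energy estimate closes by Gronwall's inequality \cite{BT,OP}. For the energy-critical NLS on $\R^d$, one uses the smoothing effects of dispersion on the whole space \cite{OOP,KMV,DLM,SSW}. Neither mechanism is available for NLS on a torus. We know of no published global result for \eqref{NLS}--\eqref{IV} with infinite energy.

\subsection{Almost Sure Global Well-Posedness}

We give $\T^d$ total measure one and write $\mu=\int|u|^2$ for the conserved mass. If $u$ solves \eqref{NLS}, then $e^{2i\mu t}u$ solves the Wick ordered equation
\begin{equation}\label{WNLS}
i\partial_tu+\Delta u=\N(u):=\Big(|u|^2-2\int|u|^2\Big)u.
\end{equation}
Our data have finite mass, so the two equations are equivalent. The critical space $Y^1$ and the smooth frequency cutoffs $P_{\leq L}$ are recalled in Section \ref{SEC:not}.

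\begin{maintheorem}\label{THM:1}
Let $d=4$ and $\al>\frac52$. Almost surely, \eqref{NLS} with the data \eqref{IV} has a global solution of the form
\[
u(t)=e^{-2i\mu t}\big(e^{it\Delta}u_0+w(t)\big),\qquad w\in C(\R;H^1)\cap Y^1_{\rm loc}.
\]
It is the only solution of this form on any interval containing $0$. For every $T>0$, the solutions with data $P_{\leq L}u_0$ converge to $u$ in probability in $C([-T,T];L^2)$ as $L\to\infty$ dyadically.

In particular, \eqref{NLS} is almost surely globally well-posed for the canonical Gaussian measures on $H^s(\T^4)$, for every $s>\frac12$.
\end{maintheorem}

\subsection{The Energy Bound and Higher Dimensions}

The main step is an a priori bound that holds in every dimension $d\geq4$. Throughout the paper we fix
\begin{equation}\label{rs}
r=1-\frac2d,\qquad r<s<\min\Big(1,\al-\frac d2\Big).
\end{equation}

Write $u=y+v$, where $y=\sum_Ny_N$ carries the random high frequencies and $v$ has energy at most $E$. The rate at which $y_N$ supplies energy to $v$ contains the term
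\[
\Im\int|v|^2v\,\Delta\cj{y_N}.
\]
Its natural size is $EN^{1-s}$, so we must gain a power of $N$. The known Strichartz bounds for $v$ are far from polynomial in $E$, and they give no useful control of the dependence of $v$ on $y_N$. We argue instead by counting, in three steps.

First, we sort all solutions obeying the energy bound into classes. There are roughly $\exp(EN^{d-2+2r})$ classes at frequency $N$, and two solutions in one class are close in $L^\infty$ at each scale. This step is deterministic.

Second, we fix a class. We let the noise at frequency $N$ evolve by a unitary flow whose potential is built from one member of the class. The noise stays Gaussian. With probability at least $\frac12$, it supplies energy at most about $EN^{r-s}$ to \emph{every} member of the class.

Third, the class of the actual solution depends on the noise. By Gaussian isoperimetry, the noise is close to the good set of every class at once. We move it into the good set of the relevant class and put the difference into $v$. This costs energy about $EN^{2(r-s)}$, which is summable in $N$.

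For $d\geq5$ the resulting bound gives weak solutions.

\begin{maintheorem}\label{THM:2}
Let $d\geq5$ and $\al>\frac d2+1-\frac2d$, and let $s$ be as in \eqref{rs}. Almost surely, \eqref{NLS} with the data \eqref{IV} has a global distributional solution
\[
u\in C(\R;L^2)\cap L^\infty_{\rm loc}\big(\R;C^s+(H^1\cap L^4)\big).
\]
It is a subsequential limit of finite energy weak solutions with data $P_{\leq L}u_0$.
\end{maintheorem}

\subsection{Remarks}

\begin{remark}\rm
The value $\al=\frac52$ is the limit of smoothing into the energy space. In the first Picard iterate of \eqref{WNLS} on $\T^4$, the interactions with $n_2=0$, $n_3=(1,0,0,0)$ and $0\neq n_1\perp n_3$ are resonant. By orthogonality, the mean square $H^1$ norm of that iterate is at least
\[
ct^2\sum_{n\in\Z^3\setminus\{0\}}|n|^{2-2\al},
\]
which is infinite for $\al\leq\frac52$. We do not claim that global existence fails in that range. We also make no claim of uniqueness in Theorem \ref{THM:2}.
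\end{remark}

\begin{remark}\rm
Several ingredients come from earlier work. The high-low splitting of random data is from \cite{CO}. Energies that contain the potential energy of the full solution appear in \cite{OOP,SSW}. Evolving the high frequencies in a potential made from lower ones goes back to Bringmann \cite{Br} and to the random averaging operators of \cite{DNY1}, whose unitarity is exploited in \cite{DNY2}. There, the potential is independent of the high frequencies by construction, on a short time interval. Here, counting and isoperimetry replace that independence. The greedy construction in Lemma \ref{LEM:cover} adapts the perceptron argument \cite{Nov} and is related to Maurey's covering lemma \cite{Pi}.
\end{remark}

Section \ref{SEC:not} fixes notation, and Section \ref{SEC:lem} collects the basic lemmata. Section \ref{SEC:LWP} contains the local theory on $\T^4$. Section \ref{SEC:GWP} proves the energy bound and both theorems.

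\section{Notation}\label{SEC:not}

We write $\jb{f,g}=\int f\cj g$ and $\|f\|_p=\|f\|_{L^p(\T^d)}$. We set
\[
S(t)=e^{it\Delta},\qquad\LL=i\partial_t+\Delta,\qquad F(u)=|u|^2u.
\]
The group $S(t)$ is $2\pi$-periodic.

The letters $L,M,N$ denote dyadic integers. Fix a smooth radial $\psi$ with $0\leq\psi\leq1$, equal to $1$ on $|x|\leq1$ and to $0$ on $|x|\geq2$. Let $P_{\leq M}$ be the multiplier $\psi(n/M)$, and let $P_{>M}=1-P_{\leq M}$. Put $P_1=P_{\leq1}$ and $P_M=P_{\leq M}-P_{\leq M/2}$ for $M\geq2$. The operator $P_{\neq0}$ removes the mean. We denote by $\HH_M\subset L^2$ the span of $\{e^{in\cdot x}:|n|\leq2M\}$.

Implicit constants may depend on $d,\al,s$ and the time $T$. When a frequency $N$ is fixed, $A\lessapprox B$ means $A\lesssim(\log N)^CB$.

We view $\N$ as the trilinear map
\[
\N(f_1,f_2,f_3)=f_1\cj{f_2}f_3-f_3\int f_1\cj{f_2}-f_1\int\cj{f_2}f_3.
\]
Its $n$th Fourier coefficient is
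\begin{equation}\label{Fourier}
\sum_{\substack{n=n_1-n_2+n_3\\ n_2\neq n_1,n_3}}\ft f_1(n_1)\cj{\ft f_2(n_2)}\ft f_3(n_3)-\ft f_1(n)\cj{\ft f_2(n)}\ft f_3(n).
\end{equation}
It obeys the same H\"older inequalities as a product. The symbol $\N[f_1,f_2,f_3]$ stands for $\N$ with these arguments in some order.

An \emph{energy solution} of \eqref{NLS} or \eqref{WNLS} is a distributional solution in $C(\R;L^2)\cap L^\infty(\R;H^1\cap L^4)$ that conserves mass and satisfies $H(u(t))\leq H(u(0))$ for all $t$. Galerkin approximation gives one for every smooth datum.

Let $I$ be a compact interval. For right-continuous $h:I\to\mathbb C$, put
\[
\|h\|_{V^2(I)}^2=\sup_I|h|^2+\sup_{t_0<\dots<t_k}\sum_j|h(t_j)-h(t_{j-1})|^2.
\]
Following \cite{HTT}, define
\[
\|w\|_{Y^\s(I)}^2=\sum_n\jb n^{2\s}\big\|e^{i|n|^2t}\ft w(t,n)\big\|_{V^2(I)}^2,
\qquad
\|f\|_{N(I)}=\sup_{\|\varphi\|_{Y^0(I)}\leq1}\Big|\int_I\jb{f,\varphi}\,dt\Big|.
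\]
Then $Y^\s\subset L^\infty_tH^\s$ and $L^1_tL^2\subset N$. Multiplication by a Lipschitz function of $t$ is bounded on $Y^\s(I)$. For continuous $w\in Y^\s$, the norm depends continuously on the endpoints of $I$.

We use three further standard facts, for $t_0\in I$ and $|I|\leq1$. The first is the duality estimate \cite[Proposition 2.11]{HTT}:
\begin{equation}\label{dual}
\|w\|_{Y^0(I)}\lesssim\|w(t_0)\|_2+\|\LL w\|_{N(I)}.
\end{equation}
For rough $\LL w$, apply it to $P_{\leq M}w$ and let $M\to\infty$. The second is the Strichartz estimate \cite{BD,KV} for the projection $P_Q$ onto a cube of side $M$:
\begin{equation}\label{Str}
\|P_Qw\|_{L^q(I\times\T^4)}\lesssim M^{2-\frac6q}\|P_Qw\|_{Y^0(I)},\qquad q>3.
\end{equation}
The third concerns the norm $\|\varphi\|_{X^{0,b}}=\|S(-t)\varphi\|_{H^b_tL^2_x}$:
\begin{equation}\label{Xsb}
\|\mathbf 1_I\varphi\|_{X^{0,b}}\lesssim\|\varphi\|_{Y^0(I)},\qquad0\leq b<\tfrac12.
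\end{equation}
It follows from $\|h(\cdot+\tau)-h\|_{L^2}\lesssim|\tau|^{1/2}\|h\|_{V^2}$.

\section{Deterministic and Probabilistic Lemmata}\label{SEC:lem}

\subsection{Deterministic Lemmata}

The first lemma says that a wave driven by a force that is small in $L^1+L^2$ has a short approximate description.

\begin{lemma}\label{LEM:cover}
Let $N\geq2$, let $a,b,\eta>0$, and suppose $M,a,a^{-1},b,\eta\leq N^{C_0}$. There is a set $\mathcal W$ of functions $[0,T]\to\HH_M$, with
\[
\log\#\mathcal W\lesssim_{C_0}\Big(1+M^d\Big(\frac\eta a+\frac{b^2}{a^2}\Big)\Big)\log N,
\]
that has the following property. Let $T'\leq T$, and let $w:[0,T')\to\HH_M$ be Lipschitz with $\|w(0)\|_2\leq b$ and
\[
|\jb{\LL w(t),\varphi}|\leq\eta\|\varphi\|_\infty+b\|\varphi\|_2\qquad\text{for all }\varphi\in\HH_M\text{ and a.e. }t.
\]
Then some $\wt w\in\mathcal W$ satisfies $\|w(t)-\wt w(t)\|_\infty\leq5a$ on $[0,T')$.
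\end{lemma}

\begin{proof}
Let $D=\dim\HH_M\sim M^d$. Let $K_x\in\HH_M$ be the reproducing kernel, so that $\jb{h,K_x}=h(x)$ and $\|K_x\|_2^2=D$. By Bernstein's inequality, there is a grid $\Gamma$ of $O(M^d)$ points with $\|h\|_\infty\leq2\max_\Gamma|h|$ on $\HH_M$. Put $t_j=jN^{-C_1}$ with $C_1$ large.

Start from $\wt w=0$ and write $h=w-\wt w$. Between the times $t_j$, and after $T'$, let $\wt w$ evolve by $S(t)$. At each $t_j<T'$, repeat the following correction as long as possible. If $|h(t_j,x)|\geq2a$ for some $x\in\Gamma$, choose $\iota\in\{\pm1,\pm i\}$ with $\Re(\cj\iota h(t_j,x))\geq a$, and add $a\iota K_x/D$ to $\wt w$.

Since
\[
\|h-a\iota K_x/D\|_2^2=\|h\|_2^2-\frac{2a}D\Re(\cj\iota h(x))+\frac{a^2}D\leq\|h\|_2^2-\frac{a^2}D,
\]
the corrections at $t_j$ stop, and then $\|h(t_j)\|_\infty\leq4a$. On the following time step, $\|\partial_th\|_\infty$ is bounded by a power of $N$ that depends only on $C_0$ and $d$. Hence $\|h\|_\infty\leq5a$ throughout, if $C_1$ is large.

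Between corrections, $\frac d{dt}\|h\|_2^2\leq10a\eta+2b\|h\|_2$. Let $X=\sup_t\|h\|_2$, and let $k$ be the total number of corrections. Both $X^2$ and $ka^2/D$ are at most $b^2+10a\eta T+2bXT$. Therefore $X^2\lesssim b^2+a\eta$ and
\[
k\lesssim D\Big(\frac\eta a+\frac{b^2}{a^2}\Big).
\]
The function $\wt w$ is determined by the list of the $k$ triples $(t_j,x,\iota)$, each of which has $N^{O(1)}$ possible values.
\end{proof}

On $\T^4$, define $\|v\|_{Z(I)}^2=\sum_Mc_M(I)^2$, where
\[
c_M(I)=M^{-\frac25}\|P_Mv\|_{L^{10}(I\times\T^4)}+M^{\frac45}\|P_Mv\|_{L^{10/3}(I\times\T^4)}.
\]
By \eqref{Str}, $\|v\|_{Z(I)}\lesssim\|v\|_{Y^1(I)}$ for $|I|\leq1$. The next lemma is a convenient form of the bilinear estimate in \cite{KV}.

\begin{lemma}\label{LEM:bil}
Let $d=4$ and $|I|\leq1$. Then
\[
\|vw\|_{L^2(I\times\T^4)}\lesssim\|v\|_{Z(I)}\|w\|_{Y^0(I)}.
\]
Moreover, for $\eta>0$, the interval $I$ splits into $O(1+\eta^{-10}\|v\|_{Z(I)}^{10})$ intervals on each of which $\|v\|_Z\leq\eta$.
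\end{lemma}

\begin{proof}
Consider $\iint P_{M_1}v\,\cj{P_{M_2}v}\,|w|^2$ with $M_1\leq M_2$. Decompose $w$ into frequency cubes of side $M_2$. Only cubes at distance $O(M_2)$ interact. Put $P_{M_1}v$ in $L^{10}$ and the other three factors in $L^{10/3}$. By \eqref{Str}, the integral is bounded by
\[
C(M_1/M_2)^{\frac25}c_{M_1}c_{M_2}\|w\|_{Y^0}^2.
\]
Schur's test gives the first claim.

Suppose that $\|v\|_{Z(I_j)}=\eta$ on $J$ disjoint subintervals. H\"older's inequality in $j$ gives $J\eta^2\lesssim J^{4/5}\|v\|_{Z(I)}^2$, which proves the second claim.
\end{proof}

We also need the large data theory. The following is \cite[Theorem 1.1]{Yue1}, together with the uniform bound established in its proof, which follows \cite{IP}.

\begin{theorem}[Yue]\label{THM:Yue}
For $\phi\in H^1(\T^4)$, equation \eqref{NLS} has a global solution $U\in C(\R;H^1)\cap Y^1_{\rm loc}$ with $U(0)=\phi$, which conserves mass and energy. For each $A$ there are $\tau_0>0$ and $C(A)$ such that $\|U\|_{Y^1([0,\tau_0])}\leq C(A)$ whenever $\|\phi\|_{H^1}\leq A$.
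\end{theorem}

\subsection{Probabilistic Lemmata}

Let $\gamma$ be a standard Gaussian vector in a finite dimensional complex Hilbert space. The following facts hold with constants independent of the dimension \cite{Bog}.
\begin{itemize}
\item (Isoperimetry) If $G$ is a Borel set with $\PP(\gamma\in G)\geq\frac12$, then
\begin{equation}\label{iso}
\PP\big(\operatorname{dist}(\gamma,G)>\lambda\big)\leq e^{-c\lambda^2}.
\end{equation}
\item (Poincar\'e inequality) $\operatorname{Var}\Phi(\gamma)\lesssim\EE|\nabla\Phi(\gamma)|^2$.
\item (Hypercontractivity) All $L^p(\Omega)$ norms, $1\leq p<\infty$, of a polynomial in $\gamma$ of bounded degree are comparable.
\item For a seminorm $p$, we have $\PP(p(\gamma)>\lambda\,\EE p(\gamma))\leq2e^{-c\lambda^2}$.
\end{itemize}

Suppose that $p_t$, $0\leq t<T$, are seminorms on $\HH_N$ that satisfy $|p_t(g)-p_{t'}(g)|\leq N^C|t-t'|\|g\|_2$. The last fact and a union bound over a fine grid of times give
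\begin{equation}\label{supt}
\EE\sup_tp_t(\gamma)\lessapprox\sup_t\EE p_t(\gamma)+N^{-10}.
\end{equation}

Define
\[
B(f)=\sup_{\|h\|_2\leq1}\Big(\big\|P_{\neq0}\big(S(t)f\,\cj{S(t)h}\big)\big\|_{L^2_tH^{-1/2}}+\big\|S(t)f\,S(t)h\big\|_{L^2_tH^{-1/2}}\Big),
\]
where $t$ ranges over one period.

\begin{lemma}\label{LEM:prob}
Let $f=\sum_{|n|\leq2N}b_ng_ne^{in\cdot x}$ with $|b_n|\leq1$ and $N\geq2$. Then
\[
\EE\|S(t)f\|_{L^\infty(\R\times\T^d)}\lessapprox N^{\frac d2},\qquad\EE B(f)\lessapprox N^{\frac{d-1}2}.
\]
\end{lemma}

\begin{proof}
The first bound follows from Bernstein's inequality in $(t,x)$ and a union bound. It also controls the part of $h$ with frequencies $|l|>4N$, because the products then have frequencies at least $2N$.

For $|l|\leq4N$, Plancherel's theorem identifies each term of $B(f)$ with the norm of a matrix $\sum_ng_nA_n$ of size $N^{O(1)}$. The matrix $A_n$ sends the basis vector indexed by $l$ to $b_n\jb k^{-1/2}$ times the basis vector indexed by $(k,j)$. In the two terms, respectively,
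\[
(k,j)=(n-l,\,|n|^2-|l|^2)\ \text{ with }k\neq0,\qquad(k,j)=(n+l,\,|n|^2+|l|^2).
\]
Both $\sum A_n^*A_n$ and $\sum A_nA_n^*$ are diagonal. The entries of the first are at most $\sum_{|n|\leq2N}\jb{n\mp l}^{-1}\lesssim N^{d-1}$. The entries of the second are at most the number of $|n|\leq2N$ on a hyperplane or a sphere, which is $O(N^{d-1})$. It remains to apply the matrix Gaussian inequality \cite[Theorem 4.1.1]{Tr}:
\[
\EE\Big\|\sum g_nA_n\Big\|\lesssim\sqrt{\log N}\,\max\Big(\Big\|\sum A_n^*A_n\Big\|,\Big\|\sum A_nA_n^*\Big\|\Big)^{\frac12}.\qedhere
\]
\end{proof}

We measure the rough part of a solution by the norm
\[
\|f\|_\GG=\sup_M\Big(M^s\|S(t)P_Mf\|_{L^\infty(\R\times\T^d)}+M^{s-\frac12}\sum_{j=1}^dB(\partial_jP_Mf)\Big).
\]
It controls $\|S(t)f\|_{L^\infty_tC^s}$. By Lemma \ref{LEM:prob} and \eqref{rs}, $\|u_0\|_\GG<\infty$ almost surely.

\section{Local Theory}\label{SEC:LWP}

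In this section $d=4$, so that $s>\frac12$. The arguments are deterministic.

\subsection{Basic Setup}

\begin{proposition}\label{PROP:local}
For every $A$ there are $\tau>0$ and $C'(A)$ with the following property. Let $u$ be the $H^1$ solution of \eqref{WNLS} with $u(0)=f+\phi$, where $f$ is a trigonometric polynomial and $\|f\|_\GG+\|\phi\|_{H^1}\leq A$. Then
\[
\|u-S(t)u(0)\|_{Y^1([0,\tau])}\leq C'(A).
\]
\end{proposition}

In the proof, constants may depend on $A$. Put $z=S(t)f$ and $v=u-z$. Then
\[
\LL v=F(v)-2\mu v+\mathcal R,\qquad\mathcal R=F(z+v)-F(v)-2\mu z.
\]

\subsection{Estimate on $\mathcal R$}

We claim that, for $|I|\leq1$,
\begin{equation}\label{Rest}
\|\mathcal R\|_{N(I)}+\|\nabla\mathcal R\|_{N(I)}\lesssim|I|^{\frac14}\big(1+\|v\|_{Y^1(I)}\big)^2.
\end{equation}
Since $z$ is bounded, $|\mathcal R|\lesssim1+|v|^2$, and $\mathcal R$ is controlled in $L^1_tL^2$. Next,
\[
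\nabla\mathcal R=O\big((1+|v|)|\nabla v|\big)+2(|u|^2-\mu)\nabla z+u^2\nabla\cj z.
\]
Lemma \ref{LEM:bil} controls the first term in $L^1_tL^2$, with a factor $|I|^{1/2}$.

For the other two terms, we first note that
\begin{equation}\label{Vhalf}
\||u|^2-\mu\|_{L^2_IH^{1/2}}+\|u^2\|_{L^2_IH^{1/2}}\lesssim|I|^{\frac14}\big(1+\|v\|_{Y^1(I)}\big)^2.
\end{equation}
Indeed, multiplication by $z\in C^s$ is bounded on $H^{1/2}$. For $|v|^2$ and $v^2$, interpolate between $L^\infty_tL^2$ and the $L^2_tH^1$ bound given by Lemma \ref{LEM:bil}.

Let $z_M=P_Mz$, and consider
\[
J_M(\varphi)=\|P_{\neq0}(\nabla z_M\,\cj\varphi)\|_{L^2_IH^{-1/2}}+\|\nabla z_M\,\varphi\|_{L^2_IH^{-1/2}}.
\]
Trivially, $J_M(\varphi)\lesssim M^{1-s}\|\varphi\|_{X^{0,0}}$. Writing $\varphi=\int e^{i\lambda t}S(t)h_\lambda\,d\lambda$ and using the definition of $\GG$, we also get $J_M(\varphi)\lesssim M^{1/2-s}\|\varphi\|_{X^{0,b}}$ for $b>\frac12$. Choose $2-2s<\theta<1$ and $\frac12<b<\frac1{2\theta}$. Interpolation and \eqref{Xsb} give
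\[
J_M(\varphi)\lesssim M^{1-s-\frac\theta2}\|\varphi\|_{Y^0(I)},
\]
which is summable in $M$. Since $|u|^2-\mu$ has mean zero, \eqref{Rest} now follows from \eqref{Vhalf}.

\begin{proof}[Proof of Proposition \ref{PROP:local}]
Let $U$ solve $\LL U=F(U)-2\mu U$ with $U(0)=\phi$. It is $e^{2i\mu t}$ times a solution of \eqref{NLS}. By Theorem \ref{THM:Yue}, $\|U\|_{Y^1([0,\tau])}\lesssim1$ for small $\tau$. Split $[0,\tau]$ into $O(\eta^{-10})$ intervals $[t_j,t_{j+1}]$ on which $\|U\|_Z\leq\eta$.

For $w=v-U$ we have
\[
|\nabla(F(U+w)-F(U))|\lesssim(|U|+|w|)^2|\nabla w|+(|U|+|w|)|w||\nabla U|,
\]
and a simpler bound holds without the gradient. Pair with $\varphi\in Y^0$ and apply Cauchy-Schwarz and Lemma \ref{LEM:bil}. With \eqref{dual} and \eqref{Rest}, the quantity $X=\|w\|_{Y^1([t_j,t])}$ satisfies
\[
X\lesssim\|w(t_j)\|_{H^1}+(\eta+X)X+\tau^{\frac14}
\]
as long as $X\leq1$ and $t\leq t_{j+1}$. Fix $\eta$ small, and then $\tau$ small. Since $w(0)=0$, continuity and induction on $j$ give $X\leq C^{j+1}\tau^{1/4}$. Hence $\|v\|_{Y^1([0,\tau])}\lesssim1$. Finally, $u-S(t)u(0)=v-S(t)\phi$.
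\end{proof}

\subsection{Estimate on Differences}

\begin{lemma}\label{LEM:diff}
For $j=1,2$, let $u_j=e^{-2i\mu_jt}(z_j+w_j)$ solve \eqref{NLS} on a compact interval $I\ni0$. Suppose that $z_j$ is a bounded linear solution and that $w_j\in C(I;H^1)\cap Y^1(I)$. Then
\[
\|u_1-u_2\|_{L^\infty_IL^2}\leq C\|u_1(0)-u_2(0)\|_2,
\]
where $C$ depends only on $|I|$ and on bounds for $\|z_j\|_{L^\infty_{t,x}}$ and $\|w_j\|_{Y^1(I)}$.
\end{lemma}

\begin{proof}
We have $u_1-u_2\in Y^0(I)$. On a subinterval $I'$ of length at most one, Lemma \ref{LEM:bil} gives
\[
\|F(u_1)-F(u_2)\|_{N(I')}\lesssim\sum_{j=1}^2\Big(|I'|\|z_j\|_{L^\infty_{t,x}}^2+\|w_j\|_{Z(I')}^2\Big)\|u_1-u_2\|_{Y^0(I')}.
\]
By the same lemma, $I$ splits into a controlled number of intervals on which the sum is small. Apply \eqref{dual} on each of them.
\end{proof}

\section{Global Theory}\label{SEC:GWP}

\subsection{Reduction of Theorems \ref{THM:1} and \ref{THM:2} to Proposition \ref{PROP:main}}

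\begin{proposition}\label{PROP:main}
Let $d\geq4$ and assume \eqref{rs}. Given $T\geq1$ and $\delta>0$, there is $E<\infty$ with the following property. For each $L$, on an event of probability at least $1-\delta$, every energy solution of \eqref{WNLS} with data $P_{\leq L}u_0$ can be written on $[0,T)$ as $u=y+v$, where $y(t)$ is a trigonometric polynomial and
\[
\|y(t)\|_\GG\lesssim1,\qquad\|\nabla v(t)\|_2^2+\|v(t)\|_4^4\leq E.
\]
\end{proposition}

The symmetry $u(t)\mapsto\cj{u(-t)}$ preserves the law of the data, so the same statement holds for negative times.

\begin{proof}[Proof of Theorem \ref{THM:1}]
Let $u_L=e^{-2i\mu_Lt}(S(t)P_{\leq L}u_0+w_L)$ be the solution of \eqref{NLS} with data $P_{\leq L}u_0$. Apply Proposition \ref{PROP:main} on a slightly larger time interval. It allows us to restart Proposition \ref{PROP:local} at every time in $[-T,T]$, with a time step independent of $L$. Adding the resulting bounds, we obtain
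\begin{equation}\label{wL}
\PP\big(\|w_L\|_{Y^1([-T,T])}\leq C(T,\delta)\big)\geq1-\delta\qquad\text{for every }L.
\end{equation}
Also, $\sup_L\|S(t)P_{\leq L}u_0\|_{L^\infty_{t,x}}\lesssim\|u_0\|_\GG<\infty$ almost surely.

By Fatou's lemma, with probability at least $1-\delta$ the bound in \eqref{wL} holds for infinitely many $L$. Along these $L$, Lemma \ref{LEM:diff} shows that $u_L$ converges in $C_tL^2$. The sequence is bounded in $L^\infty_tL^4$, so it converges in $C_tL^3$, and the limit $u$ solves \eqref{NLS}.

The limit $w$ of $w_L$ lies in $Y^1$ by lower semicontinuity. Its Fourier coefficients are continuous and $\sum_n\jb n^2\sup_t|\ft w(t,n)|^2<\infty$. Hence $w\in C_tH^1$. Lemma \ref{LEM:diff} gives uniqueness. Since $\delta$ and $T$ are arbitrary, $u$ is almost surely global. Finally, \eqref{wL} and Lemma \ref{LEM:diff}, applied to $u_L$ and $u$, give convergence in probability.
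\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
Choose energy solutions $u_L$ of \eqref{NLS} with data $P_{\leq L}u_0$. Apply Proposition \ref{PROP:main} in both time directions, with $(T,\delta)$ replaced by $(j,2^{-j-1}\delta)$ for $j\geq1$. With probability at least $1-\delta$, all these bounds hold for infinitely many $L$.

Along this sequence, $u_L$ is locally bounded in $L^\infty_t(H^r\cap L^4)$ and $\partial_tu_L$ is locally bounded in $L^\infty_tH^{-d}$. By the Arzel\`a-Ascoli theorem, a subsequence converges locally in $C_tL^2$, and hence in $C_tL^3$. The limit solves \eqref{NLS} and inherits the bounds. Now let $\delta\to0$.
\end{proof}

\subsection{Basic Setup}

The rest of the paper proves Proposition \ref{PROP:main}. Fix $T$ and $L$. Let $N_0$ be a large dyadic integer, and set $E=N_0$. No implicit constant depends on $L$ or $N_0$.

\medskip\noindent{\bf The noise.}
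Choose smooth real symbols $\chi_N$ with $\sum_N\chi_N^2=1$. Here $\chi_1$ is supported in $|n|\leq2$, and for $N\geq2$ the symbol $\chi_N=\chi(\cdot/N)$ is supported in $N/2\leq|n|\leq2N$. We may realize the data as
\[
u_0=\sum_N(1+|\nabla|^{2\al})^{-\frac12}\chi_N\gamma_N,
\]
where the $\gamma_N$ are independent standard Gaussian vectors in $\HH_N$. Then
\[
P_{\leq L}u_0=\sum_N\s_N\gamma_N,\qquad\s_N(n)=\frac{\psi(n/L)\chi_N(n)}{\sqrt{1+|n|^{2\al}}}.
\]
Only finitely many $\s_N$ are nonzero. For $N\geq2$, the symbol $N^\al\s_N$ is a smooth bump at scale $N$, uniformly in $L$.

\medskip\noindent{\bf Codes.}
Call a function on $\T^d$ \emph{controlled} if it can be written as $y+v$ with
\begin{equation}\label{ctrl}
\|P_My\|_\infty\leq M^{-r}\quad\text{for all }M,\qquad\|\nabla v\|_2^2+\|v\|_4^4\leq E.
\end{equation}
A controlled function $u$ satisfies $\|u\|_4\lesssim E^{1/4}$, $\|P_Mu\|_2\lesssim E^{1/2}M^{-r}$, and
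\begin{equation}\label{force}
|\jb{P_M\N(u),\varphi}|\lesssim EM^{-1}\|\varphi\|_\infty+E^{\frac12}M^{-r}\|\varphi\|_2.
\end{equation}
For $M<16$ this follows from $\|\N(u)\|_1\lesssim E^{3/4}$. For $M\geq16$ we have $P_M\N(P_{\leq M/16}u)=0$, so we may assume that one factor is $P_{>M/16}v$ or $P_{>M/16}y$. Put that factor in $L^2$ or $L^\infty$, respectively, and the other two in $L^4$.

For $N>N_0$, define the tolerances
\[
a_M=N^{-2r}M\max(1,M/N)^{d-2},\qquad M\leq N^2.
\]

\begin{lemma}\label{LEM:code}
There is a finite set $\KK_N$ of families $\kappa=(\kappa_M)_{M\leq N^2}$ of functions on $[0,T]\times\T^d$, with
\begin{equation}\label{count}
\log\#\KK_N\lessapprox EN^{d-2+2r},
\end{equation}
that has the following property. Let $u\in C([0,T');L^2)$, $T'\leq T$, solve \eqref{WNLS} and be controlled at each time. Then for some $\kappa\in\KK_N$,
\begin{equation}\label{match}
\|P_Mu(t)-\kappa_M(t)\|_\infty\leq5a_M\qquad\text{for all }t<T'\text{ and }M\leq N^2.
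\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{LEM:cover} to each $P_Mu$, with $a=a_M$, $\eta\sim E/M$ and $b\sim E^{1/2}M^{-r}$. Since $d-2-2r\geq0$, we have
\[
M^{d-1}a_M^{-1}+M^{d-2r}a_M^{-2}\leq2N^{d-2+2r}
\]
for every $M$. There are $O(\log N)$ values of $M$.
\end{proof}

When \eqref{match} holds, we say that $u$ \emph{matches} $\kappa$ on $[0,T')$.

\medskip\noindent{\bf Classes.}
A pair $(y,v)$ on $[0,T')$, $0<T'\leq T$, is \emph{admissible} if:
\begin{itemize}
\item $y$ is a Lipschitz function with values in some $\HH_M$;
\item $y+v\in C_tL^2$ solves \eqref{WNLS};
\item \eqref{ctrl} holds at each time;
\item $\|P_M\LL y\|_2\leq E^{1/2}M^{-r}$ for all $M$ and a.e. $t$.
\end{itemize}

We construct the rough part one frequency at a time. Suppose that $y_{<N}=\sum_{N_0<N'<N}y_{N'}$ is given on $[0,T]$, where $y_{N'}$ has frequencies $N'/2\leq|n|\leq2N'$ and satisfies \eqref{ygood} below. Fix $\kappa\in\KK_N$, and put
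\[
y^\flat=P_{\leq N/64}\,y_{<N}.
\]
Let $\CC=\CC(y_{<N},\kappa)$ be the set of admissible pairs $(y,v)$ such that $P_{\leq N/64}\,y=y^\flat$ and $y+v$ matches $\kappa$.

Choose a representative $(\wt y,\wt v)\in\CC$ whose lifespan $\wt T$ is within $N^{-3}$ of the supremum of the lifespans in $\CC$. Set
\[
\wt u=\wt y+\wt v,\qquad\wt U=y^\flat+\wt v,\qquad V=2P_{\neq0}|\wt U|^2.
\]
We put $V=0$ for $t\geq\wt T$, and also if $\CC$ is empty. Thus $V$ is real and $\|V(t)\|_2\lesssim E^{1/2}$.

\medskip\noindent{\bf The rough wave.}
Let $\Pi$ be the orthogonal projection onto $\HH_N$. For $g\in\HH_N$, define $\xi$ and $y_N$ on $[0,T]$ by
\begin{equation}\label{xi}
\LL\xi=\Pi(V\xi),\qquad\xi(0)=g,\qquad y_N=\s_N\xi.
\end{equation}
Then $\LL y_N=\s_N(V\xi)$. The map $g\mapsto\xi(t)$ is unitary. Hence, if $g$ is a standard Gaussian vector, so is $\xi(t)$ for each $t$. Note that $\CC$ and $V$ do not depend on $g$.

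Write $y_{\leq N}=y_{<N}+y_N$. The energy supplied at frequency $N$ is measured by
\begin{align*}
\Lambda_N(v)&=\Im\jb{\N(v+y^\flat),\Delta y_N}+\Im\jb{\LL y_N,\Delta v},\\
R_N(v)&=\Im\jb{\N(v+y_{\leq N})-\N(v+y_{<N}),\Delta y_{\leq N}}\\
&\qquad+\Im\jb{\N(v+y_{<N})-\N(v+y^\flat),\Delta y_N}.
\end{align*}

\begin{proposition}\label{PROP:shell}
Let $N_0$ be large and $N>N_0$. For each $y_{<N}$ and $\kappa$ as above, there is a Borel set $G(y_{<N},\kappa)\subset\HH_N$ of Gaussian measure at least $\frac12$ with the following properties. For $g\in G(y_{<N},\kappa)$, we have on $[0,T]$
\begin{equation}\label{ygood}
\|y_N\|_\infty\lesssim N^{-s},\qquad\|\LL y_N\|_2\lesssim E^{\frac12}N^{-s},\qquad\|y_N\|_\GG\leq1,
\end{equation}
with constants that do not depend on the earlier steps. Moreover, for every $(y,v)\in\CC$ and every $t$ in its interval of definition,
\begin{equation}\label{supply}
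\Big|\int_0^t\big(\Lambda_N(v)+R_N(v)\big)\,dt'\Big|\lessapprox EN^{r-s}.
\end{equation}
\end{proposition}

We prove this in Subsections \ref{SUB:Lambda} and \ref{SUB:R}. First we deduce the energy bound.

\begin{proof}[Proof of Proposition \ref{PROP:main}]
\emph{Step 1: moving the noise.}
For every sequence of codes $\kappa^N\in\KK_N$, $N>N_0$, we define $y_N$ inductively. Put
\[
D_N=E^{\frac12}N^{\frac d2-1+r}(\log N)^{C_2},
\]
with $C_2$ large. Given $y_{<N}$, enumerate a countable dense subset of $G(y_{<N},\kappa^N)$. Let $g^N$ be its first element with
\begin{equation}\label{move}
\|g^N-\gamma_N\|_2\leq2D_N,
\end{equation}
and define $y_N$ by \eqref{xi} with $g=g^N$.

For a fixed sequence of codes, $y_{<N}$ takes countably many values and is a measurable function of $(\gamma_{N'})_{N'<N}$. It is therefore independent of $\gamma_N$. By \eqref{iso} and \eqref{count}, the probability that the construction fails for some sequence of codes is at most
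\[
\sum_{N>N_0}e^{-cD_N^2}\prod_{N_0<N'\leq N}\#\KK_{N'}\leq\sum_{N>N_0}e^{-N}.
\]
Also,
\[
\EE\Big(\Big\|\nabla\sum_{N\leq N_0}\s_N\gamma_N\Big\|_2^2+\|P_{\leq L}u_0\|_4^4\Big)\lesssim N_0^{2-2s}=o(E),
\]
because $s>\frac12$. Take $N_0$ large. With probability at least $1-\delta$, the construction succeeds for all sequences of codes and the quantity in parentheses is at most $E/1000$. We work on this event.

\smallskip
\emph{Step 2: the decomposition.}
Let $u$ be an energy solution with data $P_{\leq L}u_0$. Let $T_*\in[0,T]$ be maximal such that $u(t)$ is controlled for $0\leq t<T_*$. By Lemma \ref{LEM:code}, for each $N$ the solution $u$ matches some $\kappa^N$ on $[0,T_*)$. If $T_*=0$, take any codes.

Let $y=\sum_{N>N_0}y_N$ correspond to these codes, and put $v=u-y$ on $[0,T]$. By \eqref{ygood}, $\|y(t)\|_\GG\lesssim1$. Since $s>r$ and $N_0$ is large, $y$ satisfies the bounds required of an admissible pair.

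At time zero,
\[
v(0)=\sum_{N\leq N_0}\s_N\gamma_N+\sum_{N>N_0}\s_N(\gamma_N-g^N).
\]
By \eqref{move}, the $N$th term of the second sum has $H^1$ norm
\[
O(N^{1-\al}D_N)\lessapprox E^{\frac12}N^{r-s}.
\]
Hence $\frac12\|\nabla v(0)\|_2^2+\frac14\|u(0)\|_4^4\leq E/400$ for large $N_0$.

\smallskip
\emph{Step 3: the energy.}
Define the Lipschitz function
\[
\Phi(t)=H(u(0))+\Re\jb{u(t),\Delta y(t)}+\tfrac12\|\nabla y(t)\|_2^2.
\]
The inequality $H(u(t))\leq H(u(0))$ says that
\begin{equation}\label{energy}
\tfrac12\|\nabla v(t)\|_2^2+\tfrac14\|u(t)\|_4^4\leq\Phi(t),
\end{equation}
with equality at $t=0$. Differentiating, we find
\begin{equation}\label{Phi}
\Phi'=\Im\jb{\N(u),\Delta y}+\Im\jb{\LL y,\Delta v}=\sum_{N>N_0}\big(\Lambda_N(v)+R_N(v)\big).
\end{equation}
The last equality follows by telescoping $\jb{\N(v+y_{\leq N}),\Delta y_{\leq N}}$ in $N$.

Let $T'\leq T$ be maximal such that $\Phi\leq E/100$ on $[0,T']$. Then $T'>0$. By \eqref{energy} and the boundedness of $y$, the pair $(y,v)$ is admissible on $[0,T')$. In particular, $T'\leq T_*$. Thus $(y,v)$, restricted to $[0,T')$, belongs to $\CC(y_{<N},\kappa^N)$ for every $N$. By \eqref{supply} and \eqref{Phi}, for $t\leq T'$,
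\[
\Phi(t)\leq\frac E{400}+CE\sum_{N>N_0}N^{r-s}(\log N)^C\leq\frac E{200}.
\]
Continuity forces $T'=T$, and the proposition follows.
\end{proof}

\subsection{Estimate on $\Lambda_N$}\label{SUB:Lambda}

We now prove Proposition \ref{PROP:shell}. From here on, $y_{<N}$ and $\kappa$ are fixed and $g$ is a standard Gaussian vector in $\HH_N$. We impose three conditions on $g$, each of which fails with probability at most $\frac16$.

The first condition is
\begin{equation}\label{cond1}
\sup_{t\leq T}\|\xi(t)\|_\infty\leq N^{\al-s},\qquad\sup_{t\leq T}\|y_N(t)\|_\GG\leq1.
\end{equation}
We have $\|\partial_t\xi\|_2\leq N^C\|g\|_2$ and $\al-s>\frac d2$. By Lemma \ref{LEM:prob} and \eqref{supt}, the probability that \eqref{cond1} fails tends to zero as $N_0\to\infty$. This condition implies \eqref{ygood}, as well as
\begin{equation}\label{yN}
\|\nabla^jy_N\|_\infty\lesssim N^{j-s},\qquad j=0,1,2.
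\end{equation}
If $\CC$ is empty there is nothing more to prove, so assume that it is not.

\medskip\noindent{\bf The representative.}
Since $\LL\wt v=\N(\wt u)-\LL\wt y$, we have
\[
\Lambda_N(\wt v)=\frac d{dt}\Re\jb{\wt v,\Delta y_N}-\Im\jb{\N(\wt u)-\N(\wt U)-\LL\wt y,\Delta y_N}.
\]
Here $\wt u-\wt U=P_{>N/64}\,\wt y=O(N^{-r})$. Therefore, at frequencies comparable to $N$, each of the functions $\wt v$, $\N(\wt u)-\N(\wt U)$ and $\LL\wt y$ has $L^2$ norm $O(E^{1/2}N^{-r})$.

These functions do not depend on $g$. Their pairings with $\Delta y_N(t)$ are thus centered Gaussians with standard deviation
\[
O(N^{2-\al}E^{\frac12}N^{-r})=O(E^{\frac12}N^{-r-s}).
\]
By \eqref{supt} and Markov's inequality, we may impose the second condition
\begin{equation}\label{cond2}
\sup_{t<\wt T}\Big|\int_0^t\Lambda_N(\wt v)\,dt'\Big|\lessapprox EN^{r-s}.
\end{equation}

\medskip\noindent{\bf The other members of the class.}
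Let $(y,v)\in\CC$. Its interval extends past $\wt T$ by at most $N^{-3}$. There $V=0$ and $|\Lambda_N(v)|\lesssim EN^2$, so this part contributes $O(E/N)$. It remains to prove, on the common interval, that
\begin{equation}\label{compare}
\Big|\int_0^t\big(\Lambda_N(v)-\Lambda_N(\wt v)\big)\,dt'\Big|\lessapprox EN^{r-s}.
\end{equation}
This estimate is deterministic. The only property of $g$ that it uses is \eqref{cond1}.

Put $e=v-\wt v$. The function $P_M(y-\wt y)$ vanishes for $M<N/64$. Otherwise it is $O(M^{-r})=O(a_M)$. Both pairs match $\kappa$, so
\[
\|P_Me\|_\infty\lesssim a_M\qquad\text{for }M\leq N^2.
\]
Interpolating with $\|P_Me\|_2\lesssim E^{1/2}M^{-1}$, we obtain
\begin{equation}\label{e4}
\|P_Me\|_4\lesssim E^{\frac14}\min\Big(1,\;N^{-r}\max(1,M/N)^{\frac d2-1}\Big).
\end{equation}
For $M>N^2$ the minimum equals $1$, so \eqref{e4} holds for every $M$.

Write $e=e^{\rm lo}+w+e^{\rm hi}$, where $e^{\rm lo}=P_{\leq N/32}\,e$ and $e^{\rm hi}=P_{>32N}\,e$. Then $\|e^{\rm lo}\|_4\lessapprox E^{1/4}N^{-r}$. Since $r\geq\frac12$,
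\begin{equation}\label{w}
\|w\|_2\lesssim E^{\frac12}N^{-1},\qquad\|w\|_4\lesssim E^{\frac14}N^{-r},\qquad\|w\|_\infty\lesssim1.
\end{equation}
The same bounds hold for $N^{-1}\nabla w$.

Call a function \emph{negligible} if its $L^1$ norm is $\lessapprox EN^{r-2}$ at each time. By \eqref{yN}, the pairing of a negligible function with $\Delta y_N$ is acceptable in \eqref{compare}. We will use the inequalities
\[
N^{-1-r}\leq N^{-\frac32}\leq N^{r-2}.
\]
Call $\beta$ \emph{small} if $\beta=\beta_1+\beta_2$ with $\|\beta_1\|_2\lesssim E^{1/2}N^{-1}$ and $\|\beta_2\|_\infty\lesssim N^{-r}$. By \eqref{w} and H\"older's inequality, for small $\beta$,
\begin{equation}\label{small}
\|\beta fw\|_1+N^{-1}\|\beta f\nabla w\|_1\lesssim EN^{-1-r}\qquad\text{if }\|f\|_4\lesssim E^{\frac14}.
\end{equation}

Expand $\N(\wt U+e)-\N(\wt U)$ trilinearly in $\wt U$, $e^{\rm lo}$, $w$ and $e^{\rm hi}$. Since $y^\flat$ has frequencies $|n|\leq N/32$, each of these four functions $f$ satisfies
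\begin{equation}\label{f}
\|f\|_4\lesssim E^{\frac14},\qquad\|P_{>M}f\|_2\lesssim E^{\frac12}M^{-1}\quad\text{for }M\geq N/32.
\end{equation}
Only output frequencies $N/2\leq|n|\leq2N$ contribute to the pairing with $\Delta y_N$.

\case{Case (a):} some factor is $e^{\rm hi}$.

Write that factor as $\sum_{M\geq64N}P_Me$. For each $M$, we may insert $P_{>M/16}$ in one of the two other factors, since the remaining part has output frequencies at least $M/4$. With $\lambda=M/N$, the bounds \eqref{e4} and \eqref{f} give the $L^1$ estimate
\[
\sum_ME^{\frac34}M^{-1}\|P_Me\|_4\lesssim\frac EN\sum_{\lambda\geq1}\min\big(\lambda^{-1},N^{-r}\lambda^{\frac d2-2}\big).
\]
The two entries of the minimum agree at $\lambda=N^{2/d}$, and the second is nondecreasing. Thus the right side is $\lessapprox EN^{-1-2/d}=EN^{r-2}$. This case determines the value of $r$.

\case{Case (b):} some factor is $e^{\rm lo}$.

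We may insert $P_{>N/32}$ in one of the two other factors, since the remaining part has output frequencies at most $3N/16$. The $L^1$ norm is then
\[
\lessapprox E^{\frac14}N^{-r}\cdot E^{\frac12}N^{-1}\cdot E^{\frac14},
\]
so this term is negligible.

\case{Case (c):} at least two factors are $w$.

These terms are negligible by \eqref{small}, because $w$ is small.

\medskip
The remaining terms have the factors $\wt U,\wt U,w$. Their sum is
\[
Vw+\wt U^2\cj w-4\wt U\Re\jb{w,\wt U}.
\]
In the last term, the first factor $\wt U$ may be replaced by $P_{>N/32}\wt U$. That term is then negligible by \eqref{w} and \eqref{f}. The other two require cancellation.

\case{Case (d):} the term $Vw$.

We combine it with the contribution $\Im\jb{\LL y_N,\Delta e}$ to $\Lambda_N(v)-\Lambda_N(\wt v)$. Let $m=\Delta\s_N$, a real multiplier with $me=mw$. Then
\[
\Im\jb{Vw,m\xi}+\Im\jb{V\xi,mw}=\Im\jb{[m,V]w,\xi}.
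\]
The kernel $\check m$ of $m$ on $\R^d$ satisfies $\int|\check m(h)|(1+N|h|)\,dh\lesssim N^{2-\al}$, and
\[
[m,V]w(x)=\int_{\R^d}\check m(h)\big(V(x-h)-V(x)\big)w(x-h)\,dh.
\]
By \eqref{ctrl}, the function $(1+N|h|)^{-1}(\wt U(\cdot+h)-\wt U)$ is small, uniformly in $h$. Hence \eqref{small} gives
\[
\|[m,V]w\|_1\lesssim N^{2-\al}EN^{-1-r}.
\]
By \eqref{cond1}, the contribution is $O(EN^{1-r-s})$, which is acceptable.

\case{Case (e):} the term $\wt U^2\cj w$.

This term is nonresonant, and we integrate by parts in time. First we truncate the coefficient. Put
\[
b=P_{\leq N}\wt u,\qquad W=b^2\,\psi(N^{-\frac34}|b|).
\]
The function $\wt U-b$ is small, so $(\wt U^2-b^2)\cj w$ is negligible. So is $(b^2-W)\cj w$, since $\|w\|_\infty\lesssim1$ and
\[
\|b^2-W\|_1\leq N^{-\frac32}\|b\|_4^4\lesssim EN^{-\frac32}.
\]
After complex conjugation, it remains to bound $\int_0^t\!\int\cj Ww\Delta y_N$.

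Using $\partial_t=i\Delta-i\LL$ and integrating by parts in space, we get
\begin{align*}
2i\int\cj Ww\Delta y_N={}&\frac d{dt}\int\cj Wwy_N-\int\partial_t\cj W\,wy_N-i\int\nabla\cj W\cdot(w\nabla y_N-y_N\nabla w)\\
&+i\int\cj Wy_N\,\LL w+i\int\cj Ww\,\LL y_N.
\end{align*}
We have
\[
\|W\|_2\lesssim E^{\frac12},\qquad\|W\|_\infty\lesssim N^{\frac32},\qquad|\nabla W|\lesssim|b||\nabla b|,\qquad|\partial_tW|\lesssim|b||\partial_tb|.
\]
We estimate the five terms on the right in order, using \eqref{yN} and \eqref{w}.
\begin{enumerate}
\item The boundary values are $O(EN^{-1-s})$.
\item We have $\partial_tb=i\Delta b-iP_{\leq N}\N(\wt u)$. Here $N^{-2}\Delta b$ is small and $\|\N(\wt u)\|_{4/3}\lesssim E^{3/4}$. By \eqref{small}, the second term is $O(EN^{1-r-s}+EN^{-s})$.
\item The function $N^{-1}\nabla b$ is small. By \eqref{small}, the third term is $O(EN^{1-r-s})$.
\item By \eqref{force} and the admissibility of both pairs,
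\[
|\jb{\LL w,\varphi}|\lesssim EN^{-1}\|\varphi\|_\infty+E^{\frac12}N^{-r}\|\varphi\|_2.
\]
Taking $\varphi=W\cj{y_N}$ shows that the fourth term is $O(EN^{1/2-s})$.
\item By \eqref{ygood}, the last term is at most $\|W\|_2\|w\|_\infty\|\LL y_N\|_2\lesssim EN^{-s}$.
\end{enumerate}
All five bounds are $O(EN^{r-s})$. This proves \eqref{compare}.

\subsection{Estimate on $R_N$}\label{SUB:R}

Here the class plays no role. We show that, at each fixed time,
\begin{equation}\label{RN}
\EE\sup_v|R_N(v)|\lesssim EN^{1-2s},
\end{equation}
where the supremum is over all $v$ with $\|\nabla v\|_2^2+\|v\|_4^4\leq E$.

By trilinear expansion, $R_N(v)$ is the imaginary part of a bounded number of terms
\begin{equation}\label{term}
\jb{\N[f_1,f_2,p],\Delta q}.
\end{equation}
With $y^\sharp=y_{<N}-y^\flat$, the possibilities are
\[
f_1,f_2\in\{v,y^\flat,y^\sharp,y_N\},\qquad(p,q)\in\{(y_N,y_{<N}),\,(y_N,y_N),\,(y^\sharp,y_N)\}.
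\]
Only $y_N=\s_N\xi(t)$ is random. Let $X=1+N^{s-\al}\|\xi(t)\|_\infty$, which has bounded moments of every order. The factors $f_j$ other than $v$ are $O(X)$, and
\[
\|p\|_\infty\lesssim XN^{-s},\qquad\|\nabla q\|_\infty\lesssim XN^{1-s},\qquad\|\Delta q\|_\infty\lesssim XN^{2-s}.
\]
Differentiating in $\xi(t)$ in a unit direction replaces a factor $y_N$ by a function with $L^2$ norm $O(N^{-\al})$, or $\Delta y_N$ by one with $L^2$ norm $O(N^{2-\al})$.

\case{Case (A):} at most one of $f_1,f_2$ is $v$.

If $v$ occurs, replace it by $e^{ik\cdot x}$ and call the resulting number $c_k$. It vanishes unless $|k|\leq6N$. Its gradient in $\xi(t)$ is $O(X^2N^{2-\al-s})$. By the Poincar\'e inequality,
\[
\operatorname{Var}c_k\lesssim N^{4-4s-d}.
\]

Next we bound the mean. In the sum in \eqref{Fourier}, neither of the unconjugated frequencies $n_1,n_3$ equals one of the conjugated frequencies $n_2,n$. Since $y_N$ occurs at least once, that sum has mean zero. The diagonal term has nonzero mean only if $y_N$ occurs at least twice, and its mean is then $O(N^{2-2\al})$. Hence $\EE|c_k|^2\lesssim N^{4-4s-d}$.

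By Cauchy-Schwarz, the expected supremum of \eqref{term} is at most
\[
CE^{\frac12}\Big(\sum_{|k|\leq6N}\jb k^{-2}N^{4-4s-d}\Big)^{\frac12}\lesssim E^{\frac12}N^{1-2s}.
\]
If $v$ does not occur, the second moment bound applies to \eqref{term} itself.

\case{Case (B):} $f_1=f_2=v$.

Recall that $p$ has frequencies comparable to $N$. The terms of the form $\jb{p,v}\jb{v,\Delta q}$ or $\jb{v,p}\jb{v,\Delta q}$ are therefore $O(X^2EN^{-2s})$. What remains is one of
\[
\int|v|^2\,P_{\neq0}(p\Delta\cj q),\qquad\int v^2\,\cj{p\Delta q}.
\]
Both $|v|^2$ and $v^2$ have $W^{1,4/3}$ norm $O(E^{3/4})$. It thus suffices to bound
\[
\jb\nabla^{-1}P_{\neq0}(p\Delta\cj q)\qquad\text{and}\qquad\jb\nabla^{-1}(p\Delta q)
\]
in $L^4$.

At a fixed point $x$, each is a polynomial in $\xi(t)$ of degree at most two. It has mean zero, since $\EE(y_N\Delta\cj{y_N})$ is constant in space and $\EE(y_N\Delta y_N)=0$. The kernel of $\jb\nabla^{-1}$, restricted to frequencies $|k|\leq4N$, has $L^2$ norm $O(N^{d/2-1})$. The Poincar\'e inequality therefore bounds the standard deviation by
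\[
CN^{2-\al-s}N^{\frac d2-1}\lesssim N^{1-2s}.
\]
Hypercontractivity gives the same bound in $L^4(\Omega)$, and we integrate in $x$. This proves \eqref{RN}.

\medskip
Since $1-2s\leq r-s$, Markov's inequality allows us to impose the third condition
\begin{equation}\label{cond3}
\int_0^T\sup_v|R_N(v)|\,dt\lesssim EN^{r-s}.
\end{equation}
Let $G(y_{<N},\kappa)$ be the set of $g$ satisfying \eqref{cond1}, \eqref{cond2} and \eqref{cond3}. It has measure at least $\frac12$. On this set, \eqref{ygood} holds, and \eqref{supply} follows from \eqref{cond2}, \eqref{compare} and \eqref{cond3}. This proves Proposition \ref{PROP:shell}, and with it Theorems \ref{THM:1} and \ref{THM:2}.

\begin{thebibliography}{99}

\bibitem{Bog} V.~I. Bogachev, \emph{Gaussian Measures}, Math. Surveys Monogr. 62, Amer. Math. Soc., 1998.

\bibitem{B94} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994).

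\bibitem{B96} J. Bourgain, \emph{Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996).

\bibitem{B98} J. Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. (1998).

\bibitem{BD} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem{Br} B. Bringmann, \emph{Almost sure local well-posedness for a derivative nonlinear wave equation}, Int. Math. Res. Not. (2021).

\bibitem{BT} N. Burq, N. Tzvetkov, \emph{Probabilistic well-posedness for the cubic wave equation}, J. Eur. Math. Soc. 16 (2014).

\bibitem{CCT} M. Christ, J. Colliander, T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{CO} J. Colliander, T. Oh, \emph{Almost sure well-posedness of the cubic nonlinear Schr\"odinger equation below $L^2(\T)$}, Duke Math. J. 161 (2012).

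\bibitem{DNY1} Y. Deng, A. Nahmod, H. Yue, \emph{Invariant Gibbs measures and global strong solutions for nonlinear Schr\"odinger equations in dimension two}, Ann. of Math. 200 (2024).

\bibitem{DNY2} Y. Deng, A. Nahmod, H. Yue, \emph{Invariant Gibbs measure and global strong solutions for the Hartree NLS equation in dimension three}, J. Math. Phys. 62 (2021).

\bibitem{DNY3} Y. Deng, A. Nahmod, H. Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228 (2022).

\bibitem{DLM} B. Dodson, J. L\"uhrmann, D. Mendelson, \emph{Almost sure local well-posedness and scattering for the 4D cubic nonlinear Schr\"odinger equation}, Adv. Math. 347 (2019).

\bibitem{HTT} S. Herr, D. Tataru, N. Tzvetkov, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\T^3)$}, Duke Math. J. 159 (2011).

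\bibitem{IP} A. Ionescu, B. Pausader, \emph{The energy-critical defocusing NLS on $\T^3$}, Duke Math. J. 161 (2012).

\bibitem{KMV} R. Killip, J. Murphy, M. Vi\c san, \emph{Almost sure scattering for the energy-critical NLS with radial data below $H^1(\R^4)$}, Comm. Partial Differential Equations 44 (2019).

\bibitem{KV} R. Killip, M. Vi\c san, \emph{Scale invariant Strichartz estimates on tori and applications}, Math. Res. Lett. 23 (2016).

\bibitem{Kwak} B. Kwak, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equations on $\T^d$}, arXiv:2411.18163.

\bibitem{Luo} Y. Luo, \emph{Almost sure local well-posedness for the nonlinear Schr\"odinger equations on $\T^d$ with non-algebraic nonlinearity}, arXiv:2608.04643.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. 227 (2022).

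\bibitem{NS} A. Nahmod, G. Staffilani, \emph{Almost sure well-posedness for the periodic 3D quintic nonlinear Schr\"odinger equation below the energy space}, J. Eur. Math. Soc. 17 (2015).

\bibitem{Nov} A. Novikoff, \emph{On convergence proofs on perceptrons}, Proc. Sympos. Math. Theory of Automata (1962).

\bibitem{OOP} T. Oh, M. Okamoto, O. Pocovnicu, \emph{On the probabilistic well-posedness of the nonlinear Schr\"odinger equations with non-algebraic nonlinearities}, Discrete Contin. Dyn. Syst. 39 (2019).

\bibitem{OP} T. Oh, O. Pocovnicu, \emph{Probabilistic global well-posedness of the energy-critical defocusing quintic nonlinear wave equation on $\R^3$}, J. Math. Pures Appl. 105 (2016).

\bibitem{Pi} G. Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--81, \'Ecole Polytechnique.

\bibitem{SSW} J. Shen, A. Soffer, Y. Wu, \emph{Almost sure scattering for the nonradial energy-critical NLS with arbitrary regularity in 3D and 4D cases}, arXiv:2111.11935.

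\bibitem{Tr} J. Tropp, \emph{An introduction to matrix concentration inequalities}, Found. Trends Mach. Learn. 8 (2015).

\bibitem{Yue1} H. Yue, \emph{Global well-posedness for the energy-critical focusing nonlinear Schr\"odinger equation on $\T^4$}, J. Differential Equations 280 (2021). The defocusing theorem is cited as numbered in arXiv:1805.09816.

\bibitem{Yue2} H. Yue, \emph{Almost sure well-posedness for the cubic nonlinear Schr\"odinger equation in the super-critical regime on $\T^d$, $d\geq3$}, Stoch. Partial Differ. Equ. Anal. Comput. 9 (2021).

\end{thebibliography}

\end{document}
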